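# Global and time-periodic motions of an undamped elastic body in a viscous fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a three-dimensional Lamé solid immersed in a Navier–Stokes fluid, with a moving interface and no damping in the solid or on the interface. For an open dense set of shapes of an elastically tethered solid, we prove that small initial data give global strong solutions that tend to rest. We also prove that small periodic forces of any period give strong periodic solutions. Both results hold for untethered solids under a symmetry assumption and the same conditions on the shape.

## 1. The problem and the results

### 1.1 The model

Let $S\Subset\Omega\subset\mathbb R^3$ be bounded smooth domains such that $\Gamma=\partial S$ and $F=\Omega\setminus\overline S$ are connected. Let $n$ be the outer normal of $S$. Fix $\nu,\rho,\mu>0$, $3\lambda+2\mu>0$ and $\kappa\ge0$. With $D$ the symmetric gradient, put
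$$\sigma(u,\pi)=2\nu Du-\pi I,\qquad \Sigma(w)=2\mu Dw+\lambda(\operatorname{div}w)I .$$
The solid occupies $S(t)=(\mathrm{id}+w(t))(S)$ and the fluid occupies $F(t)=\Omega\setminus\overline{S(t)}$. The equations are
$$
\begin{aligned}
&u_t+(u\cdot\nabla)u-\operatorname{div}\sigma(u,\pi)=f_e,\quad \operatorname{div}u=0 &&\text{in }F(t),\\
&\rho w_{tt}-\operatorname{div}\Sigma(w)+\kappa w=h_e&&\text{in }S,\\
&u\circ(\mathrm{id}+w)=w_t&&\text{on }\Gamma,\\
&\Sigma(w)n=[\sigma(u,\pi)\circ(\mathrm{id}+w)]\operatorname{Cof}(I+\nabla w)\,n&&\text{on }\Gamma,\\
&u=0\ \text{ on }\partial\Omega,\qquad |S(t)|=|S|.
\end{aligned}\tag{1}
$$
The tether $\kappa w$ is conservative, so fluid viscosity is the only dissipation. To prevent drift we assume throughout:

**(A)** Either $\kappa>0$, or $\kappa=0$ and the domains and data are symmetric under the three coordinate reflections.

In the second case we seek symmetric solutions, and all solution operators below preserve the symmetry. No nonzero infinitesimal rigid displacement is symmetric. Hence in both cases Korn's inequality gives
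$$\int_S\Sigma(w):\nabla\bar w+\kappa|w|^2\gtrsim\|w\|_{H^1}^2. \tag{2}$$

### 1.2 Previous results

References are from memory, and the novelty claims are to the best of my knowledge.

**Initial value problem.** Local existence is due to Coutand–Shkoller (2005), with improvements by Kukavica–Tuffaha, Raymond–Vanninathan and Boulakia–Guerrero–Takahashi. Small-data global results are known in three settings:

- with a *damped* solid: Ignatova–Kukavica–Lasiecka–Tuffaha (2014, 2017), who also use the term $\kappa w$, and Kukavica–Ożański (2024);
- with an undamped Lamé solid and a *fixed* interface: Disser–Luckas (arXiv, 2022);
- with the undamped *wave equation* near a *flat* interface: a recent preprint of Coutand.

**Periodic problem.** Galdi–Mohebbi–Zakerzadeh–Zunino (2014) asked whether fluid viscosity alone prevents resonance. Thin structures were treated by Casanova and by Mîndrilă–Schwarzacher. For thick solids, the weak solutions of Mîndrilă–Roy and the strong solutions of Brandt–Mîndrilă–Roy (the source paper, [BMR]) require viscoelastic damping. Without damping, Mosný–Muha–Schwarzacher–Webster (arXiv, 2024) treat the *linear* heat–wave system on fixed domains.

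I know of no global or periodic strong existence theorem for an undamped thick solid with a curved moving interface. We prove both.

### 1.3 New results

For a function $z$ with a trace on $\Gamma$, let $Ez$ be the harmonic function in $F$ equal to $z$ on $\Gamma$ and to $0$ on $\partial\Omega$. Put
$$\xi=Ew,\quad \eta=\mathrm{id}+\xi,\quad v=u\circ\eta,\quad p=\pi\circ\eta,\quad U=(v,p,w).$$
Write $\|\cdot\|_s$ for the spatial $H^s$ norm and $|\cdot|_{m,s}$ for the $H^m_tH^s_x$ norm. The space $\mathcal X^m$ consists of the triples with $v=w_t$ on $\Gamma$, $v=0$ on $\partial\Omega$, and finite norm
$$\|U\|_{\mathcal X^m}=|v|_{m,1}+|p|_{m-1,0}+|v|_{1,3}+|p|_{1,2}+|w|_{1,3}+|w|_{3,1}.$$

Let $K$ be the Gauss curvature of $\Gamma$. Our geometric condition is:

**(G)** For some $\theta_0\in\mathbb S^2$, the function $\theta_0\cdot x$ on $\Gamma$ has only nondegenerate critical points, and on some line parallel to $\theta_0$ the critical points $x_1,\dots,x_l$ ($l\geq1$) satisfy $|K(x_1)|^{-1/2}>\sum_{i=2}^l|K(x_i)|^{-1/2}$.

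Define also
$$\widehat{1_S}(\zeta)=\int_Se^{i\zeta\cdot x}dx,\qquad P(k)=\|\widehat{1_S}(k\,\cdot)\|_{L^2(\mathbb S^2)},\qquad\mathcal K=\{k>0:P(k)=0\}.$$
A period $T$ is *resonant* if $\rho\omega^2=\kappa+(\lambda+2\mu)k^2$ for some $\omega\in\frac{2\pi}T\mathbb Z$ and $k\in\mathcal K$.

Smooth initial values $(v_0,w_0,w_1)$ of $(v,w,w_t)$ are *compatible* if the unforced system (1), written for $U$, has a formal power series solution in $t$ with smooth coefficients and these initial values. This is necessary for a smooth solution. It holds, for example, if $v_0=0$ and $w_0,w_1\in C_c^\infty(S)$ are small.

**Theorem 1 (global existence).** Assume (A), (G) and $\mathcal K=\emptyset$. There are $s_0,\varepsilon_0,C>0$ such that, for all compatible data with $\varepsilon=\|(v_0,w_0,w_1)\|_{s_0}\le\varepsilon_0$, the unforced system (1) has a solution on $[0,\infty)$ with $\|U\|_{\mathcal X^7}\le C\varepsilon$. Moreover,
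$$\|v(t)\|_3+\|p(t)\|_2+\|w(t)\|_3+\|w_t(t)\|_2\to0\qquad(t\to\infty).$$

**Theorem 2 (periodic solutions).** Assume (A) and (G), and let $T$ be nonresonant. There are $R,\varepsilon_0,C>0$ such that, for $T$-periodic forces with $\varepsilon=\|f_e\|_{C^8(\mathbb R\times\overline\Omega)}+|h_e|_{14,1}\le\varepsilon_0$, system (1) has exactly one $T$-periodic solution with $\|U\|_{\mathcal X^7}\le R$. It satisfies $\|U\|_{\mathcal X^7}\le C\varepsilon$.

**Proposition 3 (admissible shapes).**

(a) (G) implies $\liminf_{k\to\infty}k^2P(k)>0$, and then $\mathcal K$ is finite.

(b) Every smooth convex body other than a ball satisfies (G).

(c) $\mathcal K=\emptyset$ if $\Gamma$ is not real analytic, or is a nonspherical ellipsoid.

(d) The shapes with (G) and $\mathcal K=\emptyset$ are open and dense in the $C^\infty$ topology.

Section 6 shows that the conditions involving $\mathcal K$ are sharp. I do not treat balls or untethered bodies without symmetry, and Theorem 1 makes no uniqueness claim.

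### 1.4 Method

The key idea of [BMR] is to fix the domain, solve the linear problem as a Fourier multiplier in time (Arendt–Bu), split off the thick solid through its Dirichlet problem, and contract. We apply this scheme both on the circle and on the whole time axis.

Without damping, estimates for the solid lose time derivatives. However, the nonlinearity involves only fluid and interface quantities, and the solid drops out of the time-integrated energy identity. The top time derivative of $v$ is therefore estimated without loss, and it pays for the losses elsewhere. The remaining obstacle is the spatial mean of the pressure, which viscosity does not control. We recover it by testing with superpositions of plane pressure waves.

Estimates on two levels, and integration by parts in time in the pressure term, are familiar from Coutand–Shkoller and Guo–Tice. The obstruction caused by the mean pressure was identified by Avalos–Triggiani and studied by Disser–Luckas.

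We use Korn's inequalities and the following standard elliptic facts (Cattabriga, Agmon–Douglis–Nirenberg, Bogovskiĭ).

- For $s=0,1,2$, the Stokes map $(v,p)\mapsto(\operatorname{div}\sigma,\operatorname{div}v,v|_{\partial F})$ from $H^{s+1}\times H^s$ to $H^{s-1}\times H^s\times H^{s+1/2}$ has the constant pressures as kernel. Its range is given by the single flux condition.
- If $v=0$ on $\partial\Omega$, then $\|v\|_3+\|p\|_2\lesssim\|\operatorname{div}\sigma\|_1+\|\operatorname{div}v\|_2+\|\sigma n\|_{H^{3/2}(\Gamma)}$.
- The Dirichlet and traction problems for $w-\operatorname{div}\Sigma(w)$ are uniquely solvable, with full elliptic regularity.
- The map $\varphi\mapsto\operatorname{div}\varphi|_F$, from $H^1_0(\Omega)^3$ to $L^2(F)$, has a bounded right inverse $\mathcal B$. (Extend the datum to $\Omega$ with mean zero.)

## 2. Geometry and test fields

**Proof of Proposition 3.** (a) For $\theta$ near $\theta_0$, the critical points $x_i(\theta)$ of $\theta\cdot x$ are nondegenerate and smooth in $\theta$. Apply stationary phase to
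$$\widehat{1_S}(k\theta)=(ik)^{-1}\int_\Gamma(\theta\cdot n)e^{ik\theta\cdot x}.$$
Uniformly near $\theta_0$, and summing over all critical points,
$$k^2\widehat{1_S}(k\theta)=2\pi\sum_i\epsilon_i|K(x_i(\theta))|^{-1/2}e^{ik\phi_i(\theta)}+O(k^{-1}),$$
where $\phi_i=\theta\cdot x_i(\theta)$ and the $\epsilon_i$ are constants of modulus one.

The spherical gradient of $\phi_i$ is the projection of $x_i$ onto $\theta^\perp$. Thus $\phi_i-\phi_1$ is nonstationary near $\theta_0$ unless $x_i(\theta_0)$ lies on the line in (G). Integrate against $\beta e^{-ik\phi_1}$, where $\beta\ge0$ is a bump function with small support near $\theta_0$. The terms off the line tend to zero, and the first term strictly dominates the others on the line. Cauchy–Schwarz gives the lower bound. Since $P^2$ is real analytic and $P(0)>0$, the set $\mathcal K$ is finite.

(b) Suppose $S$ is convex and (G) fails. By Sard's theorem, for almost every $\theta$ there are exactly two critical points, both nondegenerate. They must lie on one line parallel to $\theta$ and have equal curvature.

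Let $H$ be the support function. The width $H(\theta)+H(-\theta)$ is Lipschitz with zero gradient almost everywhere, so it is a constant $b$. At each boundary point, $S$ is then enclosed by a tangent ball of radius $b$. Hence $K>0$ and $H$ is smooth.

The matrix $Q=\nabla^2_{\mathbb S^2}H+HI$ has determinant $1/K$, and $Q(\theta)+Q(-\theta)=bI$. Equality of curvatures gives $\det Q=\det(bI-Q)$, that is, $\Delta_{\mathbb S^2}H+2H=b$. So $H-b/2$ is linear and $S$ is a ball.

(c) The following argument is classical in the Pompeiu problem (Williams). If $k\in\mathcal K$, the outgoing solution of $(\Delta+k^2)\psi=1_S$ has zero far field. By Rellich's lemma and unique continuation it vanishes outside $S$. Its real part satisfies
$$\psi\in C^\infty(\overline S),\qquad\Delta\psi+k^2\psi=1\text{ in }S,\qquad \psi=|\nabla\psi|=0\text{ on }\Gamma. \tag{3}$$
A smooth boundary admitting a solution of (3) is real analytic (Kinderlehrer–Nirenberg, Ann. Scuola Norm. Sup. Pisa, 1977; Williams, Indiana Univ. Math. J., 1981).

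For a nonspherical ellipsoid $x_0+LB_1$, the value $\widehat{1_S}(k\theta)$ is a nonzero multiple of $\widehat{1_{B_1}}(kL^\top\theta)$. The radial profile of $\widehat{1_{B_1}}$ has isolated zeros and $|L^\top\theta|$ is nonconstant, so $P(k)>0$.

(d) Condition (G) persists under small perturbations, since critical points off the line through $x_1$ stay off it. The constants in (a) are locally uniform in the shape, and $P$ is continuous in $(S,k)$. This proves openness.

For density, choose by Sard's theorem a direction $\theta_0$ with nondegenerate critical points. Apply $x\mapsto x+s\chi(x)e$, where $e\perp\theta_0$ and the cutoff $\chi$ equals $1$ near one critical point and $0$ near the others. This map preserves heights. For small $s\ne0$ the moved critical point is alone on its line, so (G) holds. A further small perturbation makes $\Gamma$ nonanalytic. ∎

From now on the time axis $\mathbb I$ is $\mathbb R$ (for Theorem 1) or $\mathbb R/T\mathbb Z$ (for Theorem 2). Its frequency set $\Lambda$ is $\mathbb R$ or $\frac{2\pi}T\mathbb Z$. Put $\tau=\rho\omega^2-\kappa$. By Proposition 3(a), the hypotheses of either theorem give
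$$P(k)\gtrsim(1+k)^{-2}\quad\text{if }\omega\in\Lambda,\ \tau>0,\ k=\sqrt{\tau/(\lambda+2\mu)}. \tag{4}$$
For functions on $F$ define
$$[z]_\omega^2=\inf_{z=z_1+z_2}\big((1+\omega^2)\|z_1\|_0^2+\|z_2\|_1^2\big).$$

**Lemma 4.** For each $\omega\in\Lambda$ there is $\Phi\in C_c^\infty(\Omega;\mathbb C^3)$ with
$$\operatorname{div}\Sigma(\Phi)+\tau\Phi=0\text{ in }S,\qquad\int_\Gamma\Phi\cdot n=1.$$
For large $|\omega|$ it satisfies, uniformly in $\omega$ and for all matrix fields $H$,
$$\|\Phi\|_s\lesssim|\omega|^s\quad(s=0,1,2),\qquad\Big|\int_FH:\nabla\Phi\Big|\lesssim[H]_\omega. \tag{5}$$

*Proof.* Take $\Phi=\chi_0\Psi$, with a fixed cutoff $\chi_0$ equal to $1$ near $\overline S$. If $\tau=0$, let $\Psi$ be a multiple of $x$. If $\tau<0$, take a multiple of $e_1e^{\alpha x_1}$ with $(\lambda+2\mu)\alpha^2=-\tau$. If $\tau>0$, take
$$\Psi(x)=k\int_{\mathbb S^2}b(\theta)\,\theta\, e^{ik\theta\cdot x}d\theta,\qquad b(\theta)=\frac{\overline{\widehat{1_S}(k\theta)}}{ik^2P(k)^2}.$$
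Then $\operatorname{div}\Sigma(\Psi)=-(\lambda+2\mu)k^2\Psi$ and $\int_S\operatorname{div}\Psi=1$.

For large $|\omega|$ we have $k\simeq|\omega|$, and $\|b\|_{L^2}\lesssim1$ by (4). Split the sphere into six pieces, each a graph of bounded slope over a coordinate plane. Plancherel's theorem in that plane, with the third coordinate of $x$ fixed, gives $\|\Psi\|_{L^2(\Omega)}\lesssim1$. Each derivative costs a factor $k$. This proves the first bound.

Let $\psi$ be a component of $\Psi$, so that $(\Delta+k^2)\psi=0$. Let $r=\operatorname{dist}(\cdot,\Gamma)$, and let $\chi$ be a cutoff equal to $1$ near $\Gamma$ and supported in a thin collar. For $z\in H^1(F)$, test the equation with $k^{-1}\chi z\sin(kr)\in H_0^1(F)$, and integrate by parts in the term containing $\cos(kr)$. Since $|\nabla r|=1$, the terms of order $k$ cancel:
$$\int_\Gamma z\psi=\frac1k\int_F\sin(kr)\nabla(\chi z)\cdot\nabla\psi-\int_F\psi\cos(kr)\operatorname{div}(\chi z\nabla r).$$
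Hence $|\int_\Gamma z\psi|\lesssim\|z\|_1$. For $H=H_1+H_2$ it follows that
$$\Big|\int_FH:\nabla\Phi\Big|=\Big|\int_FH_1:\nabla\Phi-\int_F\operatorname{div}H_2\cdot\Phi-\int_\Gamma H_2n\cdot\Psi\Big|\lesssim|\omega|\|H_1\|_0+\|H_2\|_1.\qquad∎$$

## 3. The linear problem at one frequency

Consider
$$
\begin{aligned}
&v_t-\operatorname{div}(\sigma(v,p)+G)=f,\qquad \operatorname{div}v=\gamma+g&&\text{in }F,\\
&\rho w_{tt}-\operatorname{div}\Sigma(w)+\kappa w=h&&\text{in }S,\\
&\Sigma(w)n=(\sigma(v,p)+G)n,\qquad v=w_t&&\text{on }\Gamma,
\end{aligned}\tag{6}
$$
with $v=0$ on $\partial\Omega$ and $\gamma=\int_\Gamma w\cdot n$. The added term $\gamma$ is a constraint stabilization in the spirit of Baumgarte. It will enforce the volume constraint, and it leaves no trace in the final solution.

For $\varphi\in H^1_0(\Omega)^3$, solutions satisfy
$$\int_F(v_t-f)\cdot\varphi+(\sigma(v,p)+G):\nabla\varphi+\int_S(\rho w_{tt}+\kappa w-h)\cdot\varphi+\Sigma(w):\nabla\varphi=0. \tag{7}$$
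Write $(6)_\omega$ and $(7)_\omega$ for these equations with $\partial_t$ replaced by $i\omega$.

**Lemma 5.** For $\omega\in\Lambda$ and $(f,G,g,h)\in H^1\times H^2\times H^2\times H^1$, problem $(6)_\omega$ has a unique solution in $H^3\times H^2\times H^3$. The solution operator is bounded and depends continuously on $\omega\in\Lambda$.

*Proof.* On triples with $v|_{\partial\Omega}=0$ define
$$\mathcal L_\omega U=\big(i\omega v-\operatorname{div}\sigma,\ \operatorname{div}v-\gamma,\ -\tau w-\operatorname{div}\Sigma,\ (\Sigma-\sigma)n,\ (v-i\omega w)|_\Gamma\big),$$
with values in $H^1\times H^2\times H^1\times H^{3/2}\times H^{5/2}$. It is polynomial in $\omega$, so it suffices to prove that it is bijective.

*Index zero.* Modulo compact operators, replace the first three entries by $-\operatorname{div}\sigma$, $\operatorname{div}v$ and $w-\operatorname{div}\Sigma$. For $\omega=0$ the new operator is triangular. Its diagonal consists of the Dirichlet Stokes map and the traction Lamé map, so its index is zero.

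For $\omega\ne0$ we show that the new operator is bijective. Remove the last datum by a lifting, and put $W=v$ in $F$ and $W=i\omega w$ in $S$. We obtain a saddle point problem for $(W,p)\in H_0^1(\Omega)^3\times L^2(F)$ with the form
$$\mathfrak a(W,\varphi)=2\nu\int_FDW:D\bar\varphi+\frac1{i\omega}\int_S\big(\Sigma(W):\nabla\bar\varphi+W\cdot\bar\varphi\big).$$
Since $|\mathfrak a(W,W)|\ge c_\omega\|W\|_1^2$ and $\mathcal B$ exists, there is a unique weak solution.

For regularity, pull the problem back by the composed flows of two fields $Z_1,Z_2\in C_c^\infty(\Omega)^3$ tangent to $\Gamma$. The pulled-back operator is smooth in the two flow parameters, in operator norm. The pulled-back data are $C^2$ with values in $H^{-1}(\Omega)\times L^2(F)$, because tangential differentiation maps $L^2$ to $(H^1)'$ on each side of $\Gamma$. Thus the pulled-back solution is $C^2$, which gives $Z_1W,\ Z_1Z_2W\in H^1(\Omega)$. Hence $W|_\Gamma\in H^{5/2}$, and Dirichlet regularity on each side applies.

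*Injectivity.* Let $\mathcal L_\omega U=0$. Integrating the divergence equation gives $(|F|+i\omega)\gamma=0$, so $\gamma=0$. The real part of $(7)_\omega$ with $\varphi=\overline W$ gives $Dv=0$. Hence $v=0$, $p$ is a constant $c$, and $\Sigma(w)n=-cn$.

If $\omega=0$, the left side of (2) equals $-c\bar\gamma=0$. So $w=0$ and $c=0$.

If $\omega\ne0$, then $w|_\Gamma=0$, and Green's formula in $S$ with the field $\Phi$ of Lemma 4 gives $c=0$. The zero extension of $w$ now solves $\operatorname{div}\Sigma(w)+\tau w=0$ in $\mathbb R^3$. Its Fourier transform vanishes almost everywhere, so $w=0$. ∎

**Lemma 6.** There is $\omega_0\geq1$ such that, uniformly for $\omega\in\Lambda$ with $|\omega|\ge\omega_0$,
$$[p]_\omega\lesssim|\omega|\|v\|_1+\|f\|_0+[G]_\omega+\|h\|_0, \tag{8}$$
$$
\begin{aligned}
\|v\|_3+\|p\|_2+\|w\|_3+\omega^2\|w\|_1\lesssim{}&\|f\|_1+\|G\|_2+\|g\|_2+\omega^2\|h\|_1\\
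&+\omega^4(\|v\|_1+\|p\|_0+\|G\|_0).
\end{aligned}\tag{9}
$$

*Proof of (8).* Let $\mathcal Q\ell$ be the mean-zero pressure of the Stokes problem in $F$ with force $\ell$, zero divergence and zero boundary values. Then $\mathcal Q$ is bounded $H^{-1}\to L^2$ and $L^2\to H^1$. Also $\mathcal Q\nabla p=p-c$, where $c$ is the mean of $p$. For $G=G_1+G_2$ the fluid equation gives
$$p-c=\mathcal Q\operatorname{div}(2\nu Dv+G_1)+\mathcal Q(f-i\omega v+\operatorname{div}G_2).$$
This proves (8) for $p-c$. Next, $(7)_\omega$ with $\varphi=\Phi$ gives
$$c=\int_F(f-i\omega v)\cdot\Phi-\int_F\big(2\nu Dv+G-(p-c)I\big):\nabla\Phi+\int_Sh\cdot\Phi-\int_\Gamma w\cdot\Sigma(\Phi)n .$$
Since $w=v/(i\omega)$ on $\Gamma$, the last term is $O(|\omega|^{-1}\|v\|_1\|\Phi\|_2)$. Now (5) bounds $|c|$ by the right side of (8).

*Proof of (9).* The traction estimate for the fluid and the Dirichlet estimate for the solid give
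$$
\begin{aligned}
\|v\|_3+\|p\|_2&\lesssim\|f\|_1+\|G\|_2+\|g\|_2+|\omega|\|v\|_1+\|w\|_3,\\
\|w\|_3&\lesssim\|h\|_1+\omega^2\|w\|_1+|\omega|^{-1}\|v\|_3.
\end{aligned}
$$
The last term is absorbed for large $|\omega|$, so it remains to bound $\omega^2\|w\|_1$.

Put $e=\Sigma(w):\nabla\bar w$ and $z=(x\cdot\nabla)w+w$. Multiplying the solid equation by $\bar z$ gives the Rellich identity
$$\tfrac12\int_S(e+\tau|w|^2)=\operatorname{Re}\int_Sh\cdot\bar z+\operatorname{Re}\int_\Gamma\Sigma(w)n\cdot\bar z-\tfrac12\int_\Gamma(x\cdot n)(e-\tau|w|^2).$$
On $\Gamma$, the full gradient $\nabla w$ is controlled by the tangential gradient and $\Sigma(w)n$, because $\mu I+(\lambda+\mu)n\otimes n$ is invertible. Korn's inequality and the interface conditions therefore yield
$$\|w\|_1\lesssim\|h\|_0+\|v\|_2+\|p\|_1+\|G\|_1 .$$
Multiply by $\omega^2$ and apply $\omega^2\|y\|_{s+1}\le\epsilon\|y\|_{s+2}+C_\epsilon\omega^4\|y\|_s$ to $y=v,p,G$. Taking $\epsilon$ small proves (9). ∎

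## 4. The linear problem with moving coefficients

Write $\partial=\partial_t$ and define
$$\mathcal A^m=H^m(\mathbb I;L^2(F))\cap H^1(\mathbb I;H^2(F))\subset L^\infty(\mathbb I\times F).$$
The data $d=(f,G,g,h)$ are measured in
$$\mathcal Y^m=\mathcal A^m\times\mathcal A^m\times\mathcal A^{m+1}\times H^{2m}(\mathbb I;H^1(S)).$$

We use the one-dimensional Moser inequalities
$$\|az\|_{H^r}\lesssim\|a\|_\infty\|z\|_{H^r}+\|a\|_{H^r}\|z\|_\infty,$$
$$\|C_r(a,z)\|_{L^2}\lesssim\|a_t\|_\infty\|z\|_{H^{r-1}}+\|a\|_{H^r}\|z\|_\infty,\qquad C_r(a,z)=\partial^r(az)-a\,\partial^rz.$$
We apply them in $t$ for fixed $x$, and then integrate in $x$. Since $H^1_tH^2_x$ is an algebra, the first inequality shows that $\mathcal A^m$ is a Banach algebra.

Let $j$ be a real scalar field and $a$ a real matrix field with
$$\|(j,a)\|_{\mathcal A^7}+\|(j_t,a_t)\|_{\mathcal A^7}\le\delta\le1. \tag{10}$$
Since $\partial C_r(a,z)=C_{r+1}(a,z)-a_t\partial^rz$, for $2\le r\le7$ we have
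$$|C_r(a,z)|_{0,0}\lesssim\delta\|z\|_{\mathcal A^{r-1}},\qquad|C_r(a,z)|_{1,0}\lesssim\delta\|z\|_{\mathcal A^r}, \tag{11}$$
and likewise for $j$. Define
$$MU=(-jv_t,\ -pa,\ -a:\nabla v,\ 0).$$
For $m=6,7$, the $\mathcal X^m$ norm controls $v,\nabla v$ in $\mathcal A^m$ and $v_t,p$ in $\mathcal A^{m-1}$. Here we use $|v|_{2,2}\lesssim|v|_{1,3}+|v|_{3,1}$. Hence
$$\|MU\|_{\mathcal Y^{m-1}}\lesssim\|(j,a)\|_{\mathcal A^7}\|U\|_{\mathcal X^m}. \tag{12}$$

Let **(L)** denote problem (6) with data $d+MU$. Although (12) loses a derivative, the solution of (L) does not.

**Proposition 7.** For $\delta$ small enough, the following hold.

(a) For $d\in\mathcal Y^7$, (L) has a unique solution in $\mathcal X^7$, and $\|U\|_{\mathcal X^7}\lesssim\|d\|_{\mathcal Y^7}$.

(b) If $U\in\mathcal X^7$ solves (L) with $d\in\mathcal Y^6$, then $\|U\|_{\mathcal X^6}\lesssim\|d\|_{\mathcal Y^6}$.

(c) In (b), if $\mathbb I=\mathbb R$ and $d=0$ for $t<0$, then $U=0$ for $t<0$.

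*Proof.* Let $\Pi_N$ be the projection onto time frequencies $|\omega|\le N$. Suppose first that $U=\Pi_NU$ solves (6) with data
$$\tilde d=(\tilde f,\tilde G,\tilde g,\tilde h)=\Pi_N(d+MU).$$
We claim that, uniformly in $N$,
$$\|U\|_{\mathcal X^m}\lesssim\|d\|_{\mathcal Y^m}\qquad(m=6,7). \tag{13}$$

Let $\mathcal Z=H^1_tL^2_x+L^2_tH^1_x$. By Plancherel's theorem its norm is the $L^2(\Lambda)$ norm of $[\hat z(\omega)]_\omega$. Indeed, the minimizing decomposition is linear in $z$ and continuous in $\omega$. Put
$$X=\|U\|_{\mathcal X^m}+\|\partial^{m-1}p\|_{\mathcal Z},\qquad Y=\|d\|_{\mathcal Y^m},\qquad Q=Y+(XY+\delta X^2)^{1/2}.$$
By (12),
$$\|\tilde d\|_{\mathcal Y^{m-1}}\lesssim Y+\delta X\le Q. \tag{14}$$
By Lemma 5, the frequencies $|\omega|\le\omega_0$ contribute $O(Q)$ to $X$. Integrating the divergence equation gives $\gamma'+|F|\gamma=-\int_F\tilde g$, so
$$\|\gamma\|_{H^{m+1}(\mathbb I)}\lesssim Y+\delta X. \tag{15}$$

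*Step 1: velocity.* Differentiate (7) $m$ times. Test with $\partial^mv$ in $F$ and $\partial^{m+1}w$ in $S$, and integrate over $\mathbb I$. The projection drops out, since it fixes the test function. The constant-coefficient inertial and elastic terms are total derivatives. Thus
$$
\begin{aligned}
2\nu|D\partial^mv|_{0,0}^2={}&\iint_F\big(\partial^mf\cdot\partial^mv-\partial^mG:\nabla\partial^mv\big)+\iint_S\partial^mh\cdot\partial^{m+1}w\\
&-\iint_F\partial^m(jv_t)\cdot\partial^mv+\iint_F\partial^m\big(p(I+a)\big):\nabla\partial^mv .
\end{aligned}
$$
The first line on the right is $O(XY)$, after moving $m$ derivatives from $w$ to $h$. The term containing $j$ equals
$$\tfrac12\iint j_t|\partial^mv|^2-\iint C_m(j,v_t)\cdot\partial^mv=O(\delta X^2).$$
Pairing the differentiated divergence equation with $\partial^mp$ shows that the last term equals
$$\iint C_m(a,p):\nabla\partial^mv-\iint\partial^{m-1}p\ \partial\big(\partial^m(g+\gamma)-C_m(a,\nabla v)\big).$$
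By (11) and (15), this is $O(XY+\delta X^2)$. Korn's inequality and the low-frequency bound give $|v|_{m,1}\lesssim Q$.

*Step 2: pressure.* Multiplication by $a$ has norm $O(\delta)$ on $H_t^1L_x^2$ and on $L_t^2H_x^1$, hence on $\mathcal Z$. Write
$$\partial^{m-1}(ap)=a\,\partial^{m-1}p+C_{m-1}(a,p).$$
The second bound in (11) then gives $\|\partial^{m-1}\tilde G\|_{\mathcal Z}\lesssim Y+\delta X$. Multiply (8) by $|\omega|^{m-1}$ and take the $L^2$ norm over $|\omega|\geq\omega_0$. With Step 1, (14) and the low-frequency bound, we obtain
$$\|\partial^{m-1}p\|_{\mathcal Z}+|p|_{m-1,0}\lesssim Q.$$

*Step 3: spatial regularity.* Multiply (9) by $|\omega|$ and take the same norm. The remaining terms of $X$ are bounded by a constant times
$$Q+|v|_{5,1}+|p|_{5,0}+|\tilde G|_{5,0}.$$
This is $O(Q)$ because $m-1\ge5$. Hence $X\lesssim Q$, which gives (13) for small $\delta$.

*Proof of (b).* The function $\Pi_NU$ solves the truncated problem with $d$ replaced by $d+M(I-\Pi_N)U$. By (12), these data converge to $d$ in $\mathcal Y^6$. Apply (13) and let $N\to\infty$.

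*Proof of (a).* Uniqueness follows from (b). By Lemma 5, (6) has a bounded solution operator $\mathcal S:\Pi_N\mathcal Y^7\to\Pi_N\mathcal X^7$. Consider
$$(I-s\Pi_NM\mathcal S)\tilde d=\Pi_Nd,\qquad0\le s\le1 .$$
Estimate (13), with coefficients $(sj,sa)$, bounds $\mathcal S\tilde d$. It follows that $\|\tilde d\|_{\mathcal Y^7}\le C_N\|\Pi_Nd\|_{\mathcal Y^7}$, uniformly in $s$. The method of continuity gives a solution for $s=1$. The functions $U_N=\mathcal S\tilde d$ satisfy (13), and a weak limit point solves (L).

*Proof of (c).* Work on $t<0$, and put $J=1+j$, $A=I+a$ and
$$\mathcal E=\tfrac12\int_FJ|v|^2+\tfrac12\int_S\big(\rho|w_t|^2+\kappa|w|^2+\Sigma(w):\nabla w\big),\qquad L^2_*=\sup_{t<0}\mathcal E+\int_{-\infty}^0\|v\|_1^2 .$$
Then $\mathcal E(-\infty)=0$, and
$$\mathcal E'+2\nu\|Dv\|_0^2=\tfrac12\int_Fj_t|v|^2+\gamma\int_Fp,\qquad\gamma'+|F|\gamma=\int_Fa:\nabla v. \tag{16}$$
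The last right side has $L^1(-\infty,0)$ norm $O(\delta L_*)$. Since $\gamma$ is bounded, solving the ODE gives
$$\|\gamma\|_{L^1\cap L^\infty}+\|\gamma'\|_{L^1}\lesssim\delta L_*.$$

The map $\varphi\mapsto A:\nabla\varphi$ has the right inverse $\mathcal B(I+a:\nabla\mathcal B)^{-1}$. Applying it to the constant $1$ gives $\varphi(t)\in H_0^1(\Omega)^3$ with $A:\nabla\varphi=1$ in $F$ and $\|\varphi\|_1+\|\varphi_t\|_1\lesssim1$. Testing (7) with this field yields
$$\int_Fp=q'+O(\mathcal E^{1/2}+\|v\|_1),\qquad q=\int_FJv\cdot\varphi+\rho\int_Sw_t\cdot\varphi=O(\mathcal E^{1/2}).$$
After one integration by parts, $|\int_{-\infty}^t\gamma\int_Fp|\lesssim\delta L_*^2$. So (16) gives $L_*^2\lesssim\delta L_*^2$, and $v$ and $w$ vanish for $t<0$. Finally, (7) and the surjectivity of $\varphi\mapsto A:\nabla\varphi$ give $p=0$. ∎

## 5. The nonlinear problem

Let $U$ be small in $\mathcal X^7$. The displacement equal to $w$ in $S$, to $\xi=Ew$ in $F$ and to $0$ outside $\Omega$ has a small Lipschitz constant. Adding the identity therefore gives a bi-Lipschitz map of $\Omega$ onto itself, and $\eta(t)$ is a $C^1$ diffeomorphism from $F$ onto $F(t)$. Put
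$$B=(\nabla\eta)^{-1},\qquad J=\det\nabla\eta=1+j,\qquad A=JB^\top=I+a.$$
Let $M_U$ be the operator $M$ with these coefficients. Define $\mathcal N(U)=(f_U,G_U,g_U,0)$ by
$$
\begin{aligned}
f_U&=-J\,\nabla v\,B(v-\xi_t)+J\,f_e\circ\eta,\\
G_U&=\nu(\nabla v\,B+B^\top\nabla v^\top)A-2\nu Dv,\\
g_U&=-\int_F(J-1-\operatorname{div}\xi).
\end{aligned}
$$
When $\mathbb I=\mathbb R$ we take $f_e=0$. Let **(NL)** denote problem (6) with data $d+M_UU+\mathcal N(U)$.

**Equivalence with (1).** Consider a time interval on which $d=(0,0,0,h_e)$. We use the chain rule, the Piola identity $\operatorname{div}A=0$, and the fact that $An$ depends only on $w|_\Gamma$. They show that (NL) is the pull-back of (1), except that incompressibility and the volume constraint are replaced by
$$A:\nabla v=V(t),\qquad V:=\gamma+g_U=|F|-\int_FJ=|S(t)|-|S|.$$
Since $v-\xi_t\in H^1_0(F)$, every small $U\in\mathcal X^7$ satisfies
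$$V'=-\int_FA:\nabla\xi_t=-\int_FA:\nabla v. \tag{17}$$
So solutions satisfy $V'=-|F|V$. If $V$ is periodic or vanishes at one time, then $V\equiv0$ and we recover (1). Conversely, small solutions of (1) solve (NL).

**Proposition 8.** There are $R,\varepsilon_1>0$ such that, if $\varepsilon=\|d\|_{\mathcal Y^7}+\|f_e\|_{C^8}\le\varepsilon_1$, then (NL) has exactly one solution with $\|U\|_{\mathcal X^7}\le R$. It satisfies $\|U\|_{\mathcal X^7}\lesssim\varepsilon$. On $\mathbb R$, data that agree for $t<0$ give solutions that agree for $t<0$.

*Proof.* Since $\xi=Ew$ and $\xi_t=Ev$, for $m=6,7$ we have
$$\|(\xi,\nabla\xi)\|_{\mathcal A^{m+1}}+\|(\xi_t,\nabla\xi_t)\|_{\mathcal A^m}\lesssim\|U\|_{\mathcal X^m}.$$
So (10) holds on the ball of radius $R$ when $R$ is small. For $U_1,U_2$ in this ball,
$$\|(j_1-j_2,a_1-a_2)\|_{\mathcal A^7}\lesssim\|U_1-U_2\|_{\mathcal X^6}. \tag{18}$$

Apart from the force term, the entries of $\mathcal N$ are convergent power series in these Banach algebras, without constant or linear terms. Moreover, $g_U$ involves only $\nabla\xi$.

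For the force term, in the periodic case, we have $\|f_e\circ\eta\|_{\mathcal A^7}\lesssim\|f_e\|_{C^7}$. The $H^7_tL^2_x$ bound is Moser's composition estimate in $t$, and the $H^1_tH^2_x$ bound follows from the chain rule. Differences are handled by the mean value formula and the same bound for $\nabla f_e$. Therefore
$$
\begin{aligned}
\|\mathcal N(U)\|_{\mathcal Y^7}&\lesssim\|U\|_{\mathcal X^7}^2+\varepsilon,\\
\|\mathcal N(U_1)-\mathcal N(U_2)\|_{\mathcal Y^6}&\lesssim(R+\varepsilon)\|U_1-U_2\|_{\mathcal X^6}.
\end{aligned}\tag{19}
$$

Let $\mathcal TU$ solve (L) with operator $M_U$ and data $d+\mathcal N(U)$. By Proposition 7(a),
$$\|\mathcal TU\|_{\mathcal X^7}\le C(\|U\|_{\mathcal X^7}^2+\varepsilon). \tag{20}$$
The difference $\mathcal TU_1-\mathcal TU_2$ solves (L) with operator $M_{U_1}$ and data
$$\mathcal N(U_1)-\mathcal N(U_2)+(M_{U_1}-M_{U_2})\mathcal TU_2 .$$
By Proposition 7(b), (12) and (18)–(20), its $\mathcal X^6$ norm is at most $C(R+\varepsilon)\|U_1-U_2\|_{\mathcal X^6}$.

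Choose $R$ small and then $\varepsilon_1\ll R$. The closed $R$-ball of $\mathcal X^7$ is complete in the $\mathcal X^6$ metric, by weak compactness, and $\mathcal T$ is a contraction on it. This gives existence and uniqueness, and (20) gives the bound.

For the last assertion, iterate from $0$ for both sets of data. Since $M_U$ and $\mathcal N$ are local in time, Proposition 7(c) shows inductively that the iterates agree for $t<0$. ∎

**Proof of Theorem 2.** Apply Proposition 8 on $\mathbb R/T\mathbb Z$ with $d=(0,0,0,h_e)$, and use the equivalence above. ∎

**Proof of Theorem 1.** We produce the initial state by forcing the system at negative times.

*Step 1: the Taylor coefficients are small.* Let $(v_i,p_i,w_i)$ be the time derivatives at $0$ of the formal solution. The solid equation gives
$$\rho w_{i+2}=\operatorname{div}\Sigma(w_i)-\kappa w_i,$$
which determines all $w_i$ and $\xi_i=Ew_i$. Suppose $v_0,\dots,v_i$ and $p_0,\dots,p_{i-1}$ are known. The differentiated momentum equation and constraint prescribe
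$$J_0v_{i+1}+A_0\nabla p_i\qquad\text{and}\qquad\operatorname{div}(A_0^\top v_{i+1}),$$
where $J_0,A_0$ are the values at $t=0$. Hence they prescribe $\operatorname{div}(J_0^{-1}A_0^\top A_0\nabla p_i)$.

The traction condition gives the Dirichlet value of $p_i$ on $\Gamma$, and $v_{i+1}|_{\partial\Omega}=0$ gives its conormal derivative on $\partial\Omega$. This coercive problem determines $p_i$, and then $v_{i+1}$. Each step loses finitely many derivatives, and its right sides are smooth expressions in the earlier coefficients that vanish at zero. Thus, for $s_0$ large and $\varepsilon$ small,
$$\|(v_i,p_i,w_i)\|_4\lesssim\varepsilon\qquad(i\le21).$$

*Step 2: an approximate solution.* Fix $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and set
$$w^*=\chi\sum_{i\le21}\frac{t^i}{i!}w_i,\qquad p^*=\chi\sum_{i\le20}\frac{t^i}{i!}p_i,\qquad v^*=Ew^*_t+\chi\sum_{i\le20}\frac{t^i}{i!}(v_i-Ew_{i+1}).$$
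By compatibility, $v_i-Ew_{i+1}$ vanishes on $\partial F$. So $U^*\in\mathcal X^7$, with norm $O(\varepsilon)$.

Define $d^*=(f^*,G^*,g^*,h^*)$ so that $U^*$ solves (NL) with data $d^*$. Explicitly, if $b$ is the residual in the traction condition, take $G^*=Eb\otimes En$, and read off $f^*,g^*,h^*$ from the other equations. Then $d^*$ is smooth, has compact support in time, and satisfies $\|d^*\|_{\mathcal Y^7}\lesssim\varepsilon$. Compatibility, together with $V(0)=0$ and (17), gives $d^*=O(t^{20})$ at $t=0$. Hence $d=1_{\{t<0\}}d^*$ also belongs to $\mathcal Y^7$, with norm $O(\varepsilon)$.

*Step 3: conclusion.* Let $U$ be the solution on $\mathbb R$ given by Proposition 8 for the data $d$. The solution for $d^*$ is $U^*$, so $U=U^*$ for $t\le0$. Thus $U$ has the prescribed initial values, and $V(0)=0$. Since $d=0$ for $t>0$, it solves the unforced system (1) there.

Finally, by interpolation,
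$$(v,p,w,w_t)\in H^1(\mathbb R;H^3\times H^2\times H^3\times H^2).$$
Functions in this space tend to zero as $t\to\infty$. ∎

## 6. Sharpness

**Proposition 9.** If $\mathcal K\ne\emptyset$, the unforced system (1) has arbitrarily small smooth solutions that do not decay. If $T$ is resonant, the conclusion of Theorem 2 is false.

*Proof.* Take $k\in\mathcal K$, $\psi$ as in (3), and $\omega>0$ with $\rho\omega^2=\kappa+(\lambda+2\mu)k^2$. Put $z=\cos(\omega t)\nabla\psi$, which is not identically zero. On $\Gamma$ we have $\nabla^2\psi=n\otimes n$. So $z$ solves the homogeneous solid equation, and
$$z=0,\qquad\Sigma(z)n=(\lambda+2\mu)\cos(\omega t)\,n\qquad\text{on }\Gamma.$$
Therefore $u=0$, $w=\varepsilon z$, $\pi=-\varepsilon(\lambda+2\mu)\cos\omega t$ solves (1). These are the pressure waves of Avalos–Triggiani and Disser–Luckas.

Now suppose $\omega\in\frac{2\pi}T\mathbb Z$, and take $f_e=0$, $h_e=\varepsilon z$. For any periodic solution, testing the solid equation with $z$ gives
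$$\varepsilon\int_0^T\!\!\int_S|z|^2=(\lambda+2\mu)\int_0^T\cos(\omega t)\int_\Gamma w\cdot n .$$
For small $w$, the constraint $\int_S\det(I+\nabla w)=|S|$ implies $|\int_\Gamma w\cdot n|\lesssim\|\nabla w\|_\infty^2$. Hence $\|U\|_{\mathcal X^7}\gtrsim\sqrt\varepsilon$, which contradicts the bound $\|U\|_{\mathcal X^7}\lesssim\varepsilon$ as $\varepsilon\to0$. ∎

Thus, under (A) and (G), small $T$-periodic forces always produce a proportionally small periodic motion if and only if $T$ is nonresonant. For an open dense set of shapes, no period is resonant.
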